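\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\bT}{\mathbb T}\newcommand{\gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}\newcommand{\fc}{\mathfrak c}\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}\newcommand{\fa}{\mathfrak a}\newcommand{\fj}{\mathfrak j}
\newcommand{\bG}{\mathbf G}\newcommand{\bGr}{\mathbf{Gr}}
\newcommand{\bX}{\mathbf X}\newcommand{\bY}{\mathbf Y}\newcommand{\sW}{\mathsf W}
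\newcommand{\KP}{\mathcal{KP}}\newcommand{\IO}{\mathrm I\Omega}\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hig}{\mathcal H}\newcommand{\Wh}{\mathcal W}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\title[Langlands duality for affine Steinberg stacks]{Langlands duality for coherent sheaves on affine Steinberg stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

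\begin{document}

\begin{abstract}
For every complex semisimple group $G$ we construct a monoidal equivalence between the derived categories of coherent sheaves on the affine spherical Steinberg stacks of $G$ and of its Langlands dual. It exchanges Wilson and 't~Hooft objects, and its graded version identifies the categories of Koszul-perverse sheaves. For semisimple groups, this proves the S-duality conjecture of Cautis and Williams and the local Langlands duality for Hitchin systems, which goes back to Bezrukavnikov, Finkelberg, and Mirkovi\'c. The starting point is Fedorov's Satake equivalence for Hodge modules.
\end{abstract}

\maketitle

\section{Introduction and Main Results}
Throughout, $G$ is a connected semisimple complex group, $\fg$ is its Lie algebra, and $\fc:=\fg/\!/G$. Subscripts $\cO$ and $\cK$ denote spaces of arcs and loops, where $\cO=\C[[t]]$ and $\cK=\C((t))$. Thus $\Gr=G_\cK/G_\cO$ is the affine Grassmannian, and $\Hig:=\fg_\cO/G_\cO$ is the stack of Higgs bundles on the formal disc. Using the Kostant section $\kappa\colon\fc\to\fg$, form the derived fiber products
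\[
 \St_G:=\Hig\times_{\fg_\cK/G_\cK}\Hig,\qquad \Wh:=\Hig\times_{\fg_\cK/G_\cK}\fc_\cK .
\]
The \emph{Steinberg stack} $\St_G$ is the cotangent stack of $G_\cO\backslash\Gr$, and $\Wh$ is the family of affine Springer fibers over the Kostant section. The bounded derived category $\Coh(\St_G)$ is monoidal under convolution $\star$. It acts on $\Coh(\Hig)$ and on $\Coh(\Wh)$; see \cite{CW} and \cite[Sect.~3]{DFP}.

A check marks the objects attached to the Langlands dual group $\check G$. We identify $\fc$ with $\check\fc$ by means of a non-degenerate invariant form on $\fg$.

\subsection{Recollection on the classical limit of the Satake equivalence}
Bezrukavnikov, Finkelberg, and Mirkovi\'c \cite[Sect.~7.9]{BFM} proposed that the derived Satake equivalence has a classical limit that is symmetric in $G$ and $\check G$. In the language of \cite{CW,DFP}, this is a monoidal equivalence $\Coh(\St_{\check G})\simeq\Coh(\St_G)$. In gauge theory it is the S-duality of line operators~\cite{Kap}. Cautis and Williams constructed an abelian category of graded sheaves on $\St_G$ and conjectured that it is preserved by the duality \cite[Conj.~1.6]{CW}. Dhillon, Fedorov, and Pantev conjectured in addition that the duality exchanges the modules $\Coh(\Hig)$ and $\Coh(\Wh)$ \cite[Conj.~1.1]{DFP}.

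Fedorov \cite{Fed} lifted the geometric Satake equivalence to Hodge modules. His aim was to obtain one piece of the duality, the semi-classical Satake functor $\Rep\check G\to\Coh(\St_G)$. The closest subsequent results are the following. Liang \cite{Lia} constructed such a functor in type A. Dhillon, Fedorov, and Pantev \cite[Thm.~1.3]{DFP} proved their conjecture over the part of $\fc_\cO$ where the cameral cover is smooth, so that all Higgs fields are regular. We work over the whole base and in all types.

\subsection{Duality for Koszul-perverse sheaves}
Let $\bT$ be the product of the double cover of the group dilating Higgs fields and the group of loop rotations. A $\bT$-module has a \emph{dilation degree} in $\frac12\Z$ and a \emph{loop degree} in $\Z$. The coefficient of $t^k$ in the Higgs field has degrees $1$ and $k$, and $\langle-1\rangle$ raises the dilation degree by one. Put
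\[
 \cA:=\Coh^\bT(\St_G),\qquad\cM:=\Coh^\bT(\Hig),\qquad\cN:=\Coh^\bT(\Wh).
\]
Let $d_\lambda$ be the dimension of the $G_\cO$-orbit $\Gr^\lambda$. Let $\cA^+\subset\cA$ consist of the objects whose dilation degrees over $\Gr^\lambda$ lie in $d_\lambda/2+\Z$. This is the parity condition of \cite[Thm.~1]{Fed}; on the need for the double cover see \cite[Rem.~1.2(ii)]{DFP}.

By \cite[Thms.~1.1, 1.2]{CW}, $\cA^+$ has a bounded t-structure whose heart $\KP_G$ is a rigid monoidal abelian category of finite length. Its objects are the \emph{Koszul-perverse sheaves}; we call them perverse. Loop shifts and powers of $[1]\langle-1\rangle$ preserve $\KP_G$. Up to these \emph{shifts}, the simple objects $\cP_{\lambda,\mu}$ are indexed by the Weyl group orbits of pairs consisting of a cocharacter $\lambda$ and a character $\mu$.

\begin{theorem}\label{th:KP}
There is a monoidal equivalence $\Sigma\colon\KP_{\check G}\xrightarrow{\simeq}\KP_G$ commuting with shifts. It takes $\check\cP_{\mu,\lambda}$ to a shift of $\cP_{\lambda,-\mu}$.
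\end{theorem}

This is \cite[Conj.~1.6]{CW} for semisimple groups.

\subsection{Local Langlands duality for Hitchin systems}

\begin{theorem}\label{th:derived}
The functor $\Sigma$ extends to a monoidal equivalence $\check\cA\simeq\cA$, and there is an equivalence $\check\cN\simeq\cM$ of module categories over it. They come from $\bT$-equivariant equivalences
\[
 \Coh(\St_{\check G})\simeq\Coh(\St_G),\qquad\Coh(\check\Wh)\simeq\Coh(\Hig)
\]
of monoidal stable $\infty$-categories and of their modules, respectively.
\end{theorem}

\subsection{Future directions}
The conjectures are stated for reductive groups, and we do not treat central tori. Also, \cite[Conj.~1.1]{DFP} asks for equivariance under all coordinate changes and all rescalings of the Higgs field by units of $\cO$. We prove equivariance only under $\bT$.

\subsection{Notation and conventions}
We fix a maximal torus $T\subset G$ with Lie algebra $\ft$ and Weyl group $\sW$. The center of $G$ is $Z$. The closure of $\Gr^\lambda$ is $X_\lambda$, and $V_\lambda$ is the irreducible representation with extreme weight $\lambda$. A \emph{sheaf} is a complex concentrated in degree zero. A \emph{free bundle} on $\Hig$ is a bundle $V\otimes\cO_\Hig$, where $V$ is a finite-dimensional representation of $G_\cO\rtimes\bT$; we denote it simply by $V$.

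\subsection{Organization of the paper}
In Section~\ref{sect:St} we show that $\KP_G$ is generated by Wilson and 't~Hooft objects and can be recovered from its action on $\cM$. In Section~\ref{sect:Satake} we construct the semi-classical Satake functor and extend it to $\check\cM$. In Section~\ref{sect:Whit} we prove that $\cM\simeq\check\cN$, so that both $\cA$ and $\check\cA$ act on $\cM$. In Section~\ref{sect:proof} we compare the two actions and prove the theorems.

Several ideas are borrowed. The use of graded de Rham complexes followed by \cite{KLV} in Section~\ref{sect:Satake} is due to Liang \cite{Lia}. It rests there on a theorem of Xin \cite{Xin} for singularities with symplectic resolutions (see also \cite{Tig}); we remove that hypothesis for Schubert varieties. Comparing Hecke categories through a Whittaker module follows the pattern of \cite{CR}. The equivalence $\cM\simeq\check\cN$ is the classical limit of a theorem of Frenkel and Gaitsgory~\cite{FG}.

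\section{Coherent sheaves on the Steinberg stack}\label{sect:St}
We write points of $\St_G$ as triples $(x_1,g,x_2)$ with $x_1=\Ad_gx_2$, so that $\cF\star M=p_{1*}(\cF\otimes p_2^*M)$ for $\cF\in\cA$ and $M\in\cM$. Direct image along the diagonal is a monoidal functor $\cM\to\cA$. Its values are the \emph{Wilson objects}, and we omit it from the notation.

The pair $(g,x_1)$ presents $\St_G$ as the quotient by $G_\cO$ of a closed derived sub-ind-scheme of $\Gr\times\fg_\cO$. Over $\Gr^\lambda$, its classical part is a subbundle $L_\lambda\subset\Gr^\lambda\times\fg_\cO$ of corank $d_\lambda$. Let $\Xi(\cF)$ be the complex obtained by pushing $\cF$ to $\Gr\times\fg_\cO$ and restricting to $\Gr\times0$.

\subsection{The super description}\label{sect:super}
The morphism $\St_G\to\Hig\times\Hig$ is ind-affine, with fiber $G_\cK\ltimes\fg_\cK[-1]$ over $(0,0)$. Recall Koszul duality for a polynomial algebra $A$ generated in degree one. On complexes of graded modules with degrees bounded below, $\C\otimes^L_A-$ is a monoidal equivalence with such complexes of comodules over $\C\otimes^L_A\C$. We apply this to $A=\C[\fg_\cO\times\fg_\cO]$, and we move the part of cohomological degree $i$ and dilation degree $w$ to cohomological degree $i+w$.

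The fiber then becomes the loop group of the ordinary supergroup $\bG:=\Pi TG$. Here $\Pi T$ is the odd tangent bundle, so $\bG(B)=G(B[\theta])$ with $\theta$ odd. The category $\cM$ becomes the derived category of graded representations of $\bG_\cO$. The category $\cA$ becomes the derived category of equivariant coherent sheaves on $\bGr:=\bG_\cK/\bG_\cO=\Pi T\Gr$, with the usual convolution. The functor $\Xi$ becomes the direct image to $\Gr$. We call this the \emph{super description}. Unless we say that we use it, degrees refer to the original description.

The t-structure of \cite[Thm.~1.1]{CW} is defined by the t-exactness of $\Xi$. In the super description it is therefore the perverse coherent t-structure of \cite{AB}. Namely, $\cF$ is perverse if near each $\Gr^\lambda$ it lives in degrees $\le-d_\lambda/2$, while its local cohomology along $\Gr^\lambda$ lives in degrees $\ge-d_\lambda/2$. Intermediate extensions are characterized by strict inequalities on the boundary. A morphism between complexes satisfying the strict inequalities, equivariant or not, extends uniquely from the open stratum.

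Consider the bundle on $\bGr^\lambda=\Pi T\Gr^\lambda$ whose fiber at $t^\lambda$ is the irreducible representation of the centralizer of $\lambda$ with extreme weight $\mu$. Its intermediate extension is $\cP_{\lambda,\mu}$. We normalize the \emph{'t~Hooft object} $\cP_\lambda:=\cP_{\lambda,0}$ so that, in the original description, it equals $\cO_{L_\lambda}\langle d_\lambda/2\rangle$ over $\Gr^\lambda$.

\subsection{Translations}
The scheme $\Spec\C[z]/z^n$ translates the disc, and hence all our spaces. Let $\cF^{(n)}$ be the direct image of $\cO\boxtimes\cF$ under the translation map; this is $\cF$ placed at the point $t=z$. It is flat over $\C[z]/z^n$ and is an iterated extension of loop shifts of $\cF$. For $V\in\Rep G$, the object $V^{(n)}$ is the representation $V[z]/z^n$ of $G_\cO$.

Let $\cF[[z]]$ denote the projective system $(\cF^{(n)})$. A \emph{meromorphic map} between such systems is an expression $z^{-N}\phi$, where $\phi$ is a compatible system of $\C[z]$-linear maps.

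\begin{lemma}\label{lm:R}
For $\cF,\cF'\in\KP_G$ there is a meromorphic isomorphism
\[
 r\colon\cF\star\cF'[[z]]\to\cF'[[z]]\star\cF,
\]
functorial and compatible with convolution in $\cF$. If one of the objects is a Wilson object, then $r$ is induced by the isomorphism $g$ between the two Higgs bundles away from the point of modification.
\end{lemma}
\begin{proof}
This is the $r$-matrix of \cite[Sect.~7]{CW} before renormalization. Place $\cF$ at $0$ and $\cF'$ at $z\in\A^1$, and convolve them in both orders on the Beilinson--Drinfeld version of $\St_G$. For $z\ne0$, factorization identifies both coherent complexes with $\cF\boxtimes\cF'$. This identification extends over $z=0$ after multiplication by a power of $z$. It remains to restrict to $\Spec\C[z]/z^n$.
\end{proof}

\subsection{Generators}
A \emph{word} is a finite direct sum of convolution products of perverse Wilson objects and objects $\cP_\lambda$.

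\begin{proposition}\label{pr:gen}
(i) Every object of $\KP_G$ is a subquotient of a word.

(ii) The natural functor $D^b(\KP_G)\to\cA^+$ is an equivalence.

(iii) A simple object with support $X_\lambda$ is a quotient of a word $M\star\cP_\lambda\star M'$, and a subobject of another such word.
\end{proposition}
For a non-equivariant analogue of (ii) see \cite{PV}.
\begin{proof}
We use the super description. For $N\gg0$ let $\bX=\bX_{\lambda,N}$ be the total space of the odd vector bundle $t^{-N}\fg_\cO/\Ad_g\fg_\cO$ over $X_\lambda$. As $\Gr$ is reduced \cite[Thm.~4.5.1]{BD}, these subschemes exhaust each component of $\bGr$. As $X_\lambda$ is Cohen--Macaulay \cite{Fal}, $\cO_\bX[d_\lambda/2]$ is an intermediate extension. We ignore shifts.

The preimage $\bY$ of $\bX$ in $\bG_\cK$ is affine. Hence every equivariant coherent complex $\cG$ on $\bX$ has a bounded above resolution $E^\bullet\otimes\cO_\bX$, where the $E^i$ are finite-dimensional graded representations of $\bG_\cO\times\bG_\cO$. Each $E^i$ is both a quotient and a subrepresentation of a sum of exterior products. Thus the monoidal category $\cC$ of subquotients of words is stable under $E^i\otimes-$. We obtain:

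$(*)$ If $\cF\in\cC$ is a complex on $\bX$, then the perverse cohomology objects of $\cF\otimes^L_{\cO_\bX}\cG$ lie in $\cC$.

Indeed, they are the cohomology objects of the complex $E^\bullet\otimes\cF$ in $\KP_G$, each being computed by a finite part of it.

(i) By $(*)$ it suffices to show that $\cO_\bX[d_\lambda/2]\in\cC$. We begin with the structure sheaf $\Lambda_N$ of $\bX_{0,N}$. As $\fg$ is spanned by nilpotent elements, there is a morphism $\A^r\to\Gr$ taking $0$ to the origin, whose differential at $0$ is an isomorphism onto $t^{-N}\fg_\cO/\fg_\cO$. Its generic point lands in some $\Gr^\nu$. So $\Pi T\A^r\to\bGr$ factors through the schematic closure $\bX'$ of $\bGr^\nu$, and $\Lambda_N$ is a quotient of $\cO_{\bX'}$.

Next, $\cO_{\bX'}$ is a subsheaf of the lowest cohomology sheaf of $\cP_\nu$. Let $\mathfrak m$ be the ideal of the origin. By the Artin--Rees lemma, $\Lambda_N$ is a subquotient of a cohomology sheaf of $\cP_\nu\otimes^L\cO/\mathfrak m^l$ for $l\gg0$. At the origin the perverse and the standard t-structures agree, so $\Lambda_N\in\cC$ by $(*)$.

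Over $\Gr^\lambda$, the scheme $\bX$ is the orbit of $t^\lambda$ under $G_\cO\ltimes\Pi t^{-N}\fg_\cO$. Thus over $\Gr^\lambda$ the object $\cO_\bX[d_\lambda/2]$ embeds into $\Lambda_N\star\cP_\lambda$. Being an intermediate extension, it is a subquotient of $\Lambda_N\star\cP_\lambda$.

(ii) A morphism $\cF\to\cF'[n]$ between perverse objects is defined on some $\bX$, and is represented by a chain map between resolutions as above. After a shift by $d_\lambda/2$, these resolutions are complexes in $\KP_G$. So the morphism is a Yoneda class, and \cite[Prop.~3.1.16]{BBD} applies.

(iii) Let $\cF$ be the simple object. The complex $R\mathcal Hom(\cP_\lambda,\cF)$ on $\bY$ lives in non-negative degrees and is non-zero in degree zero. A finite-dimensional subrepresentation $E$ of its sections gives a non-zero map $E\otimes\cP_\lambda\to\cF$, which proves the first claim. The second is proved in the same way.
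\end{proof}

\subsection{The action on Higgs bundles}
The category $\cM$ is rigid and is generated by free bundles. So $\cE:=\Ind\Coh^\bT(\Hig\times\Hig)$ is the category of continuous $\Rep\bT$-linear endofunctors of $\Ind\cM$. The action gives a monoidal functor $U\colon\cA\to\cE$, which is the direct image. The category $\cM$ is a direct sum of blocks indexed by the characters $\chi$ of $Z$. Let $U_\chi(\cF)$ be the restriction of $U(\cF)$ to the block $\chi$, so that $U=\bigoplus U_\chi$.

\begin{proposition}\label{pr:faithful}
For $\cF,\cF'\in\KP_G$ and $i\le0$ we have
\[
 \Hom(\cF,\cF'[i])=\Hom(U_\chi\cF,U_\chi\cF'[i]).
\]
\end{proposition}
\begin{proof}
We use the super description, in which $U$ takes global sections on $\bG_\cK$, viewed as a $\bG_\cO$-bimodule. It suffices to work on each large invariant closed subscheme $\bX\subset\bGr$ of finite type. Let $\bY\subset\bG_\cK$ be its preimage.

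For an equivariant sheaf $\cG$ put $\tilde\cG:=\Gamma(\bY,\cG)\otimes\cO_\bY$. By adjunction, $\RHom(U\cG,U\cG')=\RHom(\tilde\cG,\cG')$. We view $\tilde\cG$ as a sheaf on $(\bY\times\bY)/\bG_\cO$, which is affine over $\bX$ by the second projection. This scheme carries the function $h=gg'^{-1}$ with values in $\bG_\cK$, and the left action of $\bG_\cO$ conjugates $h$.

Take a nilpotent $e\in\fg$ and a linear functional on $\End(\fg)[\theta]$. Let $u_k$ and $f_k$ be the coefficients of $t^k$ in its values on $\Ad_h$ and on $[\ad e,\Ad_h]$. They vanish for $k\ll0$, and up to sign
\begin{equation}\label{eq:uf}
 (et^n)\cdot u_{n+k}=f_k .
\end{equation}
The functions $f_k$, for all choices, cut out the subscheme $h\in Z$.

In Steps 1 and 2, $\cG'$ is an equivariant quasi-coherent sheaf, and $K\subset\bG_\cO$ is a congruence subgroup acting trivially on $\bX$ and on $\cG'$. Let $\fk$ be its Lie superalgebra.

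\emph{Step 1.} A local section $m$ of $\tilde\cG$ is killed by $et^n$ for $n\gg0$. Thus $f_km=(et^n)(u_{n+k}m)\in\fk\tilde\cG$. So every map $\tilde\cG\to\cG'$ factors through the restriction of $\tilde\cG$ to $h\in Z$. This gives $\Hom(U\cG,U\cG')=\Hom(\cG,\cG')\otimes\C[Z]$, that is,
\[
 \Hom(U_\chi\cG,U_\chi\cG')=\Hom(\cG,\cG').
\]
Applying this to retractions, we see that $U_\chi$ is injective on $\Ext^1(\cG,\cG')$. Hence the cone $C(\cG,\cG')$ of $\RHom(\cG,\cG')\to\RHom(U_\chi\cG,U_\chi\cG')$ lives in degrees $\ge1$.

\emph{Step 2.} Let $\cG$ be coherent, and let $j$ be the embedding of an invariant open set disjoint from its support. We claim that $\RHom(\tilde\cG,Rj_*j^*\cG')=0$.

Resolve the target by modules induced from $K$, and then use the \v Cech and bar resolutions. This reduces the claim to $\Ext_K^*(M,E)=0$. Here $E$ is a trivial module, and $M$ is an equivariant module on an affine scheme where the $f_k$ have no common zero. Shrinking $K$ and passing to a finite cover, we may assume that one even function $f=f_k$ is invariant and invertible.

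Let $\fa\subset\fk$ be spanned by $v_i=et^{n_i}$, where $n_1\ll\dots\ll n_r$, and put $y_i=u_{n_i+k}/f$. By \eqref{eq:uf}, $v_iy_i=1$ and $v_iy_l=0$ for $l<i$. As $v_r$ is locally nilpotent, it is surjective on $M$, and its kernel is stable under $y_1,\dots,y_{r-1}$. By induction, $H_q(\fa,M)=0$ for $q<r$.

The groups $\Ext^*_K(M,E)$ are computed by the complex $\Hom(M,\Lambda^\bullet\fk^*\otimes E)$, where $\fk^*$ is the continuous dual. Its Hochschild--Serre spectral sequence for the subalgebra $\fa$ starts with
\[
 H^q\bigl(\fa,\Hom(M,\Lambda^p(\fk/\fa)^*\otimes E)\bigr).
\]
As $e$ is nilpotent, $\Lambda^p(\fk/\fa)^*$ has a finite filtration with trivial subquotients. So these groups vanish for $q<r$. Since $r$ is arbitrary, the claim follows.

\emph{Step 3.} The $i$-th cohomology sheaf $\cG$ of $\cF$ is supported on the union $Y_i$ of the orbits with $d_\lambda\le-2i$. The complex $R\Gamma_{Y_i}\cF'$ lives in degrees $\ge i$, and a congruence subgroup acts trivially on its cohomology. By Step~2, $C(\cG[-i],\cF')=C(\cG[-i],R\Gamma_{Y_i}\cF')$. By Step~1 this lives in degrees $\ge1$. Hence so does $C(\cF,\cF')$.
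\end{proof}

\subsection{The regular semisimple locus}\label{sect:generic}
Put $R:=\C[\fc_\cO]$, and let $\Delta\in R$ be the discriminant at $t=0$. The superscript $\circ$ and the word \emph{generically} refer to the locus $\Delta\ne0$. We call a sheaf \emph{torsion free} if $\Delta$ acts on it injectively. Equality of maps from a sheaf to a torsion free sheaf can be checked generically.

Generically, the centralizer $J$ of the Kostant section is a torus. It becomes $T$ on the $\sW$-cover $\ft_\cO^\circ\to\fc_\cO^\circ$, and $\check J$ is the dual torus. We have $\Hig^\circ=BJ_\cO$ and $\Wh^\circ=\Gr_J$, and the classical part of $\St_G^\circ$ is the groupoid $J_\cO\backslash J_\cK/J_\cO$.

For a bundle $W$ on $\check\Hig$ or $\check\Hig^\circ$ put $W_\kappa:=\kappa^*W$. Let $\epsilon=\pm1$. The Cartier duality between $\check J_\cO$ and $\Gr_J$ \cite{CC} gives an exact symmetric monoidal equivalence $C_\epsilon$ from vector bundles on $\check\Hig^\circ$ to sheaves on $\Gr_J$ that are finite and flat over $\fc_\cO^\circ$. The direct image of $C_\epsilon(W)$ to $\fc_\cO^\circ$ is $W_\kappa$, and the character $h\mapsto\mu(h(z))$ corresponds to the point $(t-z)^{\epsilon\mu}$. We also regard $C_\epsilon(W)$ as a sheaf on $\St_G^\circ$ with trivial action of $J_\cO$.

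Fix a regular $x\in\ft\subset\fg_\cO$. For $\cF\in\cA$, the restriction to $\Gr\times\{x\}$ is supported at the points $t^\lambda$. Let $c_{\lambda,\mu}(\cF)\in\Z[q^{\pm1}]$ be the loop-graded Euler characteristic of its weight $\mu$ part at $t^\lambda$. On the characters of the fibers at $x$ of objects of $\cM$, the object $\cF$ acts by
\begin{equation}\label{eq:diff}
 \sum_{\lambda,\mu}c_{\lambda,\mu}(\cF)\,e^\mu D_\lambda,\qquad D_\lambda e^\nu=q^{\langle\lambda,\nu\rangle}e^\nu,
\end{equation}
where $q$ is a suitable generator of the character group of loop rotations.

\section{The semi-classical Satake functor}\label{sect:Satake}
\subsection{Graded de Rham complexes}
For an irreducible variety $X$ of dimension $d$, with intersection cohomology Hodge module $\IC_X$, put
\[
 \IO^k_X:=\gr^F_{-k}\DR(\IC_X)[k-d].
\]
We use the following results of Saito \cite{Sai}. This complex equals $\Omega^k$ on the smooth locus and lives in degrees $\le d-k$. Its Grothendieck dual is $\IO^{d-k}_X[d]$. The functor $\gr^F\DR$ commutes with exterior products and projective direct images. For a projective resolution $\pi$, the complex $\IO^k_X$ is a direct summand of $R\pi_*\Omega^k$.

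The splitting is canonical once an ample class is chosen \cite{Del}, so it commutes with any connected group acting on the resolution. For $X_\lambda$ we can use a Bott--Samelson resolution, which has finitely many $T$-fixed points.

\begin{lemma}\label{lm:weights}
Let $\gm$ act on a smooth quasi-projective variety $Y$ with finitely many fixed points, so that the attracting cells cover $Y$. Grade so that functions on the cells have non-negative degrees. Let $\cV$ be an equivariant bundle whose fibers at the fixed points have degrees $\ge m$. Then $H^j(Y,\Omega^k\otimes\cV)$ has degrees $\ge m$, and degree $m$ occurs only if $j=k$.
\end{lemma}
\begin{proof}
Filter by the cells. The cohomology with support in a cell of codimension $c$ with fixed point $p$ lives in degree $c$. It has the character of
\[
 \C[x]\otimes y_1^{-1}\cdots y_c^{-1}\C[y^{-1}]\otimes\Lambda^k(dx,dy)\otimes\cV_p,
\]
where the tangent coordinates $x$ have positive degrees and the normal coordinates $y$ have negative degrees. Degree $m$ requires the factor $dy_1\cdots dy_c$ and no factor $dx$.
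\end{proof}

\begin{proposition}\label{pr:IOmega}
The complex $\IO^k_{X_\lambda}$ lives in degrees $\le k$, and $\IO^k_{X_\lambda}[d_\lambda/2]$ is the intermediate extension of $\Omega^k_{\Gr^\lambda}[d_\lambda/2]$.
\end{proposition}
\begin{proof}
By duality it is enough to prove the upper bounds. Near a boundary orbit $\Gr^\mu$, the variety $X_\lambda$ is the product of an affine space and the transversal slice $\cS$, of dimension $2n>0$. We must show that $H^{j,k}:=H^j(\cS,\IO^k_\cS)$ vanishes unless $j\le k$ and $j<n$. By descending induction on $\mu$, the proposition holds on the complement $\cS'$ of the vertex of $\cS$.

Take the vertex in the open Iwahori orbit of $\Gr^\mu$, so that the preimage of $\cS$ in the Bott--Samelson resolution is smooth. Loop rotation contracts $\cS$. Perturb a large multiple of it by a generic cocharacter of $T$, and use the resulting grading. By Lemma~\ref{lm:weights}, $H^{j,k}$ has degrees $\ge0$, and $H^{j,k}_0=0$ for $j\ne k$. Thus the spectral sequence $H^{j,k}\Rightarrow IH^{j+k}(\cS)$ degenerates in degree zero. The support condition for $\IC_\cS$ gives $H_0^{k,k}=0$ for $k\ge n$.

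Now let $m>0$. By local duality, the local cohomology of $\IO^k_\cS$ at the vertex has degrees $\le0$. So $H^{j,k}_m=H^j(\cS',\IO^k)_m$. The open stratum of $\cS$ carries a symplectic form $\sigma$, homogeneous of some degree $l>0$ \cite[Sect.~2]{KWWY}. For $k\le n$, the isomorphism $\sigma^{n-k}\colon\Omega^k\to\Omega^{2n-k}$ extends to $\cS'$ by the induction hypothesis. Hence
\[
 H^{j,k}_m\simeq H^{j,2n-k}_{m+l(n-k)},
\]
and the right hand side vanishes for $j>k$. So for every $k$, $H^{j,k}_m\ne0$ implies $j\le\min(k,2n-k)$.

It remains to exclude $j=k=n$. By Cartan's formula for the Euler vector field, the complex $(H^{n,\bullet}_m,d)$ is exact. We have just seen that all its terms other than $H^{n,n}_m$ vanish, so this term vanishes too.
\end{proof}

\subsection{The 't Hooft objects}

\begin{proposition}\label{pr:P}
(i) $\Xi(\cP_\lambda)=\bigoplus_k\IO^k_{X_\lambda}[k]\langle d_\lambda/2-k\rangle$.

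(ii) $\cP_\lambda$ is a torsion free sheaf.

(iii) The composition factors of $\cP_\lambda\star\cP_\mu$ are objects $\cP_\nu$, with the tensor product multiplicities of $\check G$.

(iv) $\cP_\lambda\star\cO_\Hig\simeq IH^*(X_\lambda)\otimes\cO_\Hig$, where the first factor has loop degree zero.

(v) If $\lambda$ is minuscule or quasi-minuscule, then $\cP_\lambda$ is generated by its global sections on $\St_G$.

(vi) The $T$-weights of the derived fiber of $\cP_\lambda\star V_\mu\in\cM$ at $0$ lie in the convex hull of $\sW\mu$.
\end{proposition}
\begin{proof}
(i) In the super description $\Xi$ is a finite direct image, so it preserves intermediate extensions. It takes the structure sheaf of $\Pi T\Gr^\lambda$ to $\Omega^\bullet_{\Gr^\lambda}$. Now apply Proposition~\ref{pr:IOmega}.

(ii) By (i) and Proposition~\ref{pr:IOmega}, $\Xi(\cP_\lambda)$ and its Grothendieck dual live in degrees $\le0$. By the graded Nakayama lemma, so do $\cP_\lambda$, viewed on $\Gr\times\fg_\cO$, and its dual relative to $\fg_\cO$. Their support lies in $\bigcup L_\mu$, which has the dimension of $\fg_\cO$ at any large finite jet level. Hence both also live in degrees $\ge0$. So $\cP_\lambda$ is a Cohen--Macaulay sheaf, and its associated points are generic points of some $L_\mu$. Since $L_\mu\supset\{t^\mu\}\times\ft_\cO$, the function $\Delta$ does not vanish there.

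(iii) Let $m\colon Y=X_\lambda\mathbin{\tilde\times}X_\mu\to\Gr$ be the convolution map. In the super description, the direct image to $Y$ of the twisted product of $\cP_\lambda$ and $\cP_\mu$ is locally $\Xi(\cP_\lambda)\boxtimes\Xi(\cP_\mu)$. So it is the intermediate extension of $\Omega^\bullet$ from the open stratum, and so is $\IO^\bullet_Y$. Therefore
\[
 \Xi(\cP_\lambda\star\cP_\mu)=\bigoplus_kRm_*\IO^k_Y[k]\langle\tfrac12\dim Y-k\rangle .
\]
By the Satake equivalence for Hodge modules \cite[Thm.~2]{Fed}, we have canonically
\[
 m_*\IC_Y=\bigoplus_\nu\IC_{X_\nu}(-e_\nu)\otimes H_\nu,\qquad e_\nu=\tfrac12(\dim Y-d_\nu).
\]
Here $H_\nu$ is a trivial Hodge structure whose dimension is the tensor product multiplicity. Thus $Rm_*\IO^k_Y=\bigoplus_\nu\IO^{k-e_\nu}_{X_\nu}[-e_\nu]\otimes H_\nu$, which gives
\[
 \Xi(\cP_\lambda\star\cP_\mu)=\bigoplus_\nu\Xi(\cP_\nu)\otimes H_\nu .
\]
Being canonical, this isomorphism is equivariant on cohomology sheaves, and the connected group $G_\cO\rtimes\gm$ acts trivially on $H_\nu$. Finally, $\Xi$ is injective on Grothendieck groups. Indeed, on the graded pieces of the filtration by support it multiplies by the non-zero class of $\bigoplus\Omega^k[k]\langle-k\rangle$ in the representation ring of a connected group.

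(iv) By (i), the fiber at $0$ is $\bigoplus R\Gamma(X_\lambda,\IO^k)[k]$. It is a summand of the Hodge cohomology of the Bott--Samelson resolution. So it equals $IH^*(X_\lambda)$, lives in cohomological degree zero, and has trivial action of $G$ and of loop rotations. Hence $\cP_\lambda\star\cO_\Hig$ is a vector bundle, and a basis of its fiber lifts to homogeneous $G$-invariant sections of loop degree zero. There are no sections of negative loop degree, so these lifts are $G_\cO$-invariant.

(v) By (i), (iv), and the Nakayama lemma, we must show that $H^k(X_\lambda,\IO^k)$ generates the $k$-th cohomology sheaf of $\IO^k$. This is clear if $k=0$ or if $\lambda$ is minuscule.

In the quasi-minuscule case, $X_\lambda$ is the projective cone over a flag variety $Y=G/P$ with an ample bundle $\cL$ \cite{NP}. Let $\pi\colon\tilde X\to X_\lambda$ be the blow-up of the vertex. It suffices to show that $H^k(Y,\Omega^k)\subset H^k(\tilde X,\Omega^k)$ generates $R^k\pi_*\Omega^k$ for $k>0$.

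Let $\tilde\fg_P\subset Y\times\fg$ be the partial Grothendieck--Springer resolution. By the Koszul resolution, the derived fiber of $R\Gamma(\tilde\fg_P,\cL^m)$ at $0\in\fg$ is $\bigoplus R\Gamma(Y,\Omega^k\otimes\cL^m)[k]$. Broer \cite[Thm.~2.4, Prop.~2.6]{Bro} showed that a dominant line bundle on $T^*(G/B)$ has no higher cohomology, and that its sections are generated over $\C[\fg]$ by its sections on $G/B$. By the Nakayama lemma, the same holds on $\tilde\fg_B$ over $\C[\fg\times\ft]$. The direct image of the structure sheaf under $\tilde\fg_B\to\tilde\fg_P$ is the base change of $\C[\ft]$ from $\C[\ft/\sW_P]$. So for $m\ge0$ the same holds for $\cL^m$ on $\tilde\fg_P$, over $\Gamma(\tilde\fg_P,\cO)$. We conclude that
\[
 H^j(Y,\Omega^k\otimes\cL^m)=0\quad(j>k),\qquad H^0(Y,\cL^m)\otimes H^k(Y,\Omega^k)\twoheadrightarrow H^k(Y,\Omega^k\otimes\cL^m).
\]
On the total space of $\cL^{-1}$, the bundle $\Omega^k$ is an extension of $\Omega_Y^{k-1}\otimes\cL$ by $\Omega^k_Y$. So the first formula shows that $R^k\pi_*\Omega^k$ is a quotient of $\bigoplus_{m\ge0}H^k(Y,\Omega^k\otimes\cL^m)$. The second gives the claim.

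(vi) The fiber is $R\Gamma(X_\lambda,\Xi(\cP_\lambda)\otimes\cV)$, where $\cV=G_\cK\times^{G_\cO}V_\mu$. Apply Lemma~\ref{lm:weights} to the Bott--Samelson resolution and to all generic cocharacters of $T$.
\end{proof}

\subsection{Tannakian structure}

\begin{proposition}\label{pr:S}
For $\epsilon=\pm1$ there is a $\Rep\bT$-linear exact monoidal functor $S_\epsilon\colon\check\cM\to\cA$ with the following properties.

(i) $S_\epsilon(V_\lambda)=\cP_{\epsilon\lambda}$, and $S_\epsilon(W^{(n)})=S_\epsilon(W)^{(n)}$ for $W\in\Rep\check G$. In particular, $S_\epsilon$ preserves perversity.

(ii) It takes free bundles to torsion free sheaves, and generically it is $C_\epsilon$. The map $r$ between two such perverse sheaves is the image of the symmetry of the tensor product.

(iii) For $W\in\Rep\check G$, the generic isomorphism $S_\epsilon(W^{(n)})\star\cO_\Hig\simeq W^{(n)}_\kappa\otimes_R\cO_\Hig$ extends to an isomorphism over $\Hig$.
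\end{proposition}
\begin{proof}
We take $\epsilon=1$. The other case differs by the inversion of $\check T$ and the sign of $\xi$ below.

\emph{Step 1.} Let $\cT\subset\KP_G$ consist of the objects whose composition factors are loop shifts of objects $\cP_\lambda$, and on which $J_\cO$ acts trivially generically. By Proposition~\ref{pr:P}(ii)--(iv), $\cT$ consists of torsion free sheaves and contains all $\cP_\lambda^{(n)}$. It is closed under convolution and subquotients.

Let $\cF,\cF'\in\cT$. Generically, their convolution is taken on the commutative group $\Gr_J$, and $r$ is the symmetry, which has no pole in $z$. Suppose that $z^Nr$ is regular, with $N>0$. Its reduction modulo $z$ vanishes generically, hence vanishes. So $r$ is regular, and its value at $z=0$ is a commutativity constraint on $\cT$.

Global sections over one fiber of $\Gr_J\to\fc_\cO^\circ$ give a fiber functor on $\cT$. By Proposition~\ref{pr:P}(iv), the one-dimensional objects are shifts of the unit. So $\cT=\Rep H$ for an affine group $H$ \cite[Prop.~1.20, Thm.~2.11]{DM}.

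In characteristic zero, tensor products of simple representations are semisimple. Thus the sums of the $\cP_\lambda$ form a tensor subcategory, which has the Grothendieck semiring of $\check G$. Its group is therefore connected reductive, and such a group is determined by its semiring \cite[Thm.~1.2]{KLV}. We obtain a tensor functor $S\colon\Rep\check G\to\cT$ with $S(V_\lambda)=\cP_\lambda$.

\emph{Step 2.} By Proposition~\ref{pr:P}(iv), $S(W)\star\cO_\Hig=\omega(W)\otimes_R\cO_\Hig$ for a tensor functor $\omega$ to free $R$-modules generated in loop degree zero. Here we use $\Gamma(\Hig,\cO)=R$; see \eqref{eq:FGT} below. So $\omega$ is a dilation-equivariant $\check G$-torsor on $\fc$.

Generically, Cartier duality makes $\check J_\cO$ act on this torsor. The weights of $\check J$ in $\omega(V_\lambda)$ lie in the convex hull of $\sW\lambda$ and include $\sW\lambda$. So $\check J$ acts as a maximal torus, in the standard way. The pro-unipotent part of $\check J_\cO$ commutes with this torus, and so acts trivially. Thus $S(W)^\circ$ is scheme-theoretically supported on the sections $t^\mu$.

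Consider the function $\xi=\mathrm{Res}\,(x_1,dg\,g^{-1})$ on the classical part of $\St_G$. It is additive under composition, so it is a derivation of the tensor functor $S$. It equals $(x(0),\mu)$ at $t^\mu$. Hence it defines a Higgs field on $\omega$, and the resulting map $\fc\to\check\fg/\check G$ is an equivariant section of the projection to $\check\fc=\fc$.

A section lands in the smooth locus of the projection, which is the regular locus. So it differs from the Kostant section by a $\gm$-equivariant torsor under the regular centralizer. The fiber of this group at $0$ is the product of a finite group and a unipotent group. So the torsor has a fixed point over $0$, and this point extends to an equivariant section by smoothness. Thus $\omega(W)=W_\kappa$, and generically $S(W)=C_1(W)$, with $\xi$ corresponding to the Higgs field. Translation gives the same statements for $W^{(n)}$. This proves (iii).

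\emph{Step 3.} The functors $W\mapsto S(W)^{(n)}$ are compatible tensor functors from $\Rep\check G$ to flat $\C[z]/z^n$-modules in $\cT$. They define a homomorphism $H\to\check G_\cO\rtimes\gm$. This extends $S$ to an exact tensor functor on $\Rep(\check G_\cO\rtimes\gm)$.

The derivations $\xi$ of these functors give a map $S(\check\fg_\cO^*)\langle-1\rangle\to\cP_0$, and hence an algebra map $S(\C[\check\fg_\cO])\to\cP_0$. As in \cite{ArB}, this extends $S$ to all morphisms of free bundles. Both extensions commute with generic restriction, which gives (ii).

\emph{Step 4.} Every bounded complex of graded vector bundles on $\check\Hig$ has a finite resolution by free bundles, by induction on the range of dilation degrees of its fibers at $0$. So $\check\cM$ is the quotient of the category of bounded complexes of free bundles by the acyclic ones. It remains to show that $S$ kills an acyclic complex $C$; we may assume that its degrees are integers.

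The complex $C$ is contractible on $\check\fg_\cO$. Hence $C\to E\otimes C$ is null-homotopic for some finite-dimensional subrepresentation $E\subset\C[\check G_\cO]$ containing~$1$. But $S(C)\to S(E)\star S(C)$ is injective on perverse cohomology, because convolution is exact. So $S(C)=0$.
\end{proof}

\section{Higgs bundles and affine Springer fibers}\label{sect:Whit}
Fix $\epsilon$. Put $S:=S_\epsilon\colon\check\cM\to\cA$, and use the opposite sign for the dual group: $\check S:=\check S_{-\epsilon}\colon\cM\to\check\cA$. Write points of $\check\Wh$ as $(x,\check g,a)$ with $x=\Ad_{\check g}\kappa(a)$, and let $\delta\in\check\cN$ be the structure sheaf of the section $\check g=1$. Define
\[
 \Phi\colon\cM\to\check\cN,\qquad\Phi(M):=\check S(M)\star\delta .
\]
Convolution with $\delta$ is the pullback along the flat morphism $\kappa\colon\fc_\cO\to\check\Hig$, followed by the direct image along a map that is an isomorphism on classical parts. So $\Phi$ takes free bundles to torsion free sheaves, and generically it is Cartier duality.

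\subsection{'t Hooft operators become Wilson operators}

\begin{proposition}\label{pr:swap}
There is an isomorphism $\alpha_W\colon\Phi(S(W)\star M)\to W\otimes\Phi(M)$, functorial in $M\in\cM$ and $W\in\check\cM$, and compatible with tensor products of free bundles $W$.
\end{proposition}
\begin{proof}
\emph{Step 1.} We first define $\alpha$ generically. We have $J_\cK=J_-\times J_\cO$, where $J_-$ is generated by the $t^\mu$ and by the kernel of evaluation at infinity on $J[t^{-1}]$. The group $J_-$ contains the points $(t-z)^\mu$. This splitting and the one for $\check J$ give generic isomorphisms
\[
 S(W)\star M\simeq W_\kappa\otimes M,\qquad W\otimes\Phi(M)\simeq W_\kappa\otimes\Phi(M).
\]
Let $\alpha_W$ be the resulting isomorphism, multiplied by $(-1)^{\langle\lambda,\mu\rangle}$ on the part where $M$ has weight $\lambda$ and $W_\kappa$ has weight $\mu$. It is functorial and compatible with tensor products. It is also $\bT$-equivariant, since both trivializations change the loop degree by the same amount.

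Take $W_0\in\Rep\check G$ and $V_0\in\Rep G$, and put $W=W_0[z]/z^m$ and $V=V_0[w]/w^n$. Consider the maps
\begin{equation}\label{eq:twoR}
\begin{aligned}
 (w-z)^Ng(w)^{-1}&\colon V\star S(W)\to S(W)\star V,\\
 (w-z)^N\check g(z)&\colon\check S(V)\star W\to W\star\check S(V).
\end{aligned}
\end{equation}
They are regular for $N$ large, independently of $m$ and $n$. In our trivializations they are the multiplications by
\[
 (w-z)^N(w-z)^{-\epsilon\langle\lambda,\mu\rangle}\quad\text{and}\quad(w-z)^N(z-w)^{-\epsilon\langle\lambda,\mu\rangle}.
\]
So generically $\alpha_W$ intertwines the actions of the two maps \eqref{eq:twoR}.

\emph{Step 2.} Let $\Psi$ be the right adjoint of $\Phi$ on ind-completions. For a free bundle $W$ put $K_W:=\Psi\circ(W\otimes-)\circ\Phi\in\cE$. For free bundles $M,M'$ we have
\[
 \RHom(M\boxtimes M'^*,K_W)=\RHom(\Phi M,W\otimes\Phi M').
\]
So $K_W$ lives in degrees $\ge0$, and $H^0K_W$ is torsion free. The kernel $US(W)$ is a sheaf, and Step~1 gives a map $\alpha_W\colon US(W)\to H^0K_W[1/\Delta]$. We claim that it is regular, that is, lands in $H^0K_W$.

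Suppose first that $W=W_0^{(m)}$, where $W_0$ is minuscule or quasi-minuscule. By Proposition~\ref{pr:S}(iii), an element $s\in W_\kappa$ gives maps $\cO_\Hig\to S(W)\star\cO_\Hig$ and $\delta\to W\otimes\delta$, which correspond under $\alpha_W$. Let $V=V_0^{(n)}$ with $V_0$ faithful. Composing with $k$ copies of the maps \eqref{eq:twoR}, we get regular maps
\[
 \gamma\colon V^{\otimes k}\to S(W)\star V^{\otimes k},\qquad\rho\colon\Phi(V^{\otimes k})\to W\otimes\Phi(V^{\otimes k}),
\]
and generically $\alpha_W\circ\Phi(\gamma)=\rho$. So $\alpha_W$ is regular on the matrix coefficients of $\gamma$, viewed as sections of $US(W)$.

These are the products of $s$ with $k$ coefficients of $(t-z)^Ng^{-1}$. As $s$, $k$, and $n$ vary, they span $\C[G_\cK]\cdot W_\kappa$. By Proposition~\ref{pr:P}(v) this subspace generates $US(W)$. The claim follows for these $W$.

Regularity passes to tensor products, by composition. It passes to quotient representations because $US$ is exact, and to subrepresentations because $W\mapsto H^0K_W$ is left exact. The representations $W_0^{(m)}$ above form a faithful self-dual family for $\check G_\cO$. Hence $\alpha_W$ is regular for all free $W$.

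\emph{Step 3.} We now have natural transformations $\alpha_W$ over the whole base. They are functorial and compatible with tensor products, since this can be checked generically. Free bundles are dualizable, so the mate of $\alpha_{W^*}$ is inverse to $\alpha_W$. Finally, the maps $US(W)\to H^0K_W\to K_W$ form a natural transformation on free bundles, and it extends to $\check\cM$ by exactness.
\end{proof}

\subsection{The equivalence}

\begin{proposition}\label{pr:FLE}
The functor $\Phi$ is an equivalence.
\end{proposition}
The second step of the proof imitates the orthogonality of eigenfunctions of Macdonald operators.
\begin{proof}
Let $N(M)$ be the cone of $\RHom(M,\cO_\Hig)\to\RHom(\Phi M,\delta)$, where we include maps of all bidegrees. As $\Phi$ is a functor of modules over the rigid category $\cM$, it is fully faithful if $N(V_\lambda)=0$ for all $\lambda$.

\emph{Step 1.} Let $m_i$ be the exponents of $\fg$. By Fishel, Grojnowski, and Teleman \cite[Thm.~B]{FGT},
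\begin{equation}\label{eq:FGT}
 H^*(\Hig,\cO)=R\otimes\Lambda(e_{i,k}\mid k\ge1),
\end{equation}
where $e_{i,k}\in H^1$ has dilation degree $m_i$ and loop degree $k$.

Let $\check\fj$ be the Lie algebra of the regular centralizer $\check J$ over all of $\fc$. It is a free module with generators of degrees $m_i$. The formal neighborhood of the section $\check g=1$ in $\check\Wh$ is the formal group of $\check J_\cK/\check J_\cO$. Hence $\Ext^*(\delta,\delta)=\Lambda_R^*(\check\fj_\cK/\check\fj_\cO)$. This has the same finite graded dimensions as \eqref{eq:FGT}.

The algebra map $H^*(\Hig,\cO)\to\Ext^*(\delta,\delta)$ is generically an isomorphism by Cartier duality. So it is injective, hence bijective. Thus $N(\cO_\Hig)=0$.

\emph{Step 2.} Both degrees are bounded below on $N(V_\lambda)$. This is clear for $\RHom(V_\lambda,\cO_\Hig)$. Next, $\RHom(\Phi V_\lambda,\delta)=\RHom(\delta,\Phi V_\lambda^*)$ is the Koszul complex of the coordinates on the above formal group, acting on the local cohomology of a coherent sheaf. Finitely many coordinates cut out the section in the support of this sheaf, so their Koszul cohomology is finitely generated over $R$. The remaining Koszul generators have positive degrees.

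Order dominant weights by inclusion of the convex hulls of their orbits. Suppose that $\lambda$ is minimal with $N(V_\lambda)\ne0$; then $\lambda\ne0$. Let $W$ be the adjoint representation of $\check G$, and put $M=S(W)\star V_\lambda$. By Proposition~\ref{pr:swap}, adjunction, and Proposition~\ref{pr:P}(iv),
\begin{equation}\label{eq:eigen}
 N(M)\simeq N(V_\lambda)\otimes I
\end{equation}
for a vector space $I$ of loop degree zero.

Order bidegrees lexicographically, starting with the loop degree. The object $M$ has a finite filtration by the bidegree of generators. Its graded pieces are $M_b\otimes\cO_\Hig$, where $M_b$ is the part of bidegree $b$ in the fiber at $0$. By Proposition~\ref{pr:P}(vi), $M_b$ contains only $V_\lambda$ and smaller representations. So $N(M)$ is filtered with graded pieces $E_b^*\otimes N(V_\lambda)$, where $E_b=\Hom_G(V_\lambda,M_b)$.

By \eqref{eq:diff}, the loop-graded Euler characteristic of $\bigoplus E_b$ is $\sum_\mu\dim W_\mu\,q^{\langle\mu,\lambda\rangle}$. Both positive and negative powers of $q$ occur. So the largest $b$ with $E_b\ne0$ has positive loop degree.

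Let $n$ be the smallest bidegree of $N(V_\lambda)$. Exactly one graded piece of $N(M)$ is non-zero in bidegree $n-b$, so $N(M)$ is non-zero there. This contradicts \eqref{eq:eigen}. Hence $\Phi$ is fully faithful.

\emph{Step 3.} Stratify $\check\Wh$ by the $\check G_\cO$-double coset of $\check g$. The stratum $\check\Wh^\lambda$ is the pullback of $L_\lambda/\check G_\cO$ along $\kappa$, so it is a limit of smooth varieties along smooth maps. It is affine over $\fc_\cO\times_\fc\ft/\sW_\lambda$, where $\sW_\lambda$ is the stabilizer of $\lambda$. Its ring of functions has non-negative loop degrees, and the part of degree zero is $\C[\ft/\sW_\lambda]$, which is positively graded by dilations.

Thus every graded coherent sheaf on the stratum has a finite resolution by twists of the structure sheaf. The object $\check\cP_\lambda\star\delta$ lies in the image of $\Phi$ and is such a twist modulo lower strata. By induction, the image of $\Phi$ generates $\check\cN$ as a thick subcategory. As $\cM$ is idempotent complete, $\Phi$ is essentially surjective.
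\end{proof}

\section{Langlands duality for Steinberg stacks}\label{sect:proof}
Transporting the action on $\check\cN$ along $\Phi$, we get a monoidal functor $\check U\colon\check\cA\to\cE$. The definition of $\Phi$ and Proposition~\ref{pr:swap} give
\begin{equation}\label{eq:letters}
 \check U(\check S(M))\simeq U(M),\qquad\check U(W)\simeq U(S(W))\qquad(M\in\cM,\ W\in\check\cM).
\end{equation}

Let $\cD\subset\cE$ be the triangulated subcategory generated by the $U_\chi(\cF)$ with $\cF\in\KP_G$. By Proposition~\ref{pr:faithful}, the objects $U_\chi(\cF)$ with $\cF$ simple satisfy Schur's lemma and have no negative Ext groups. So they are the simple objects in the heart $\cD^\heartsuit$ of a bounded t-structure on $\cD$. In particular, $\cD$ is thick and $\cD^\heartsuit$ is monoidal. Each $U_\chi$ embeds $\KP_G$ into $\cD^\heartsuit$ as a full subcategory closed under subquotients. By \eqref{eq:letters}, $\check U$ takes words into $\cD^\heartsuit$.

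\subsection{Exactness}

\begin{proposition}\label{pr:exact}
$\check U(\KP_{\check G})\subset\cD^\heartsuit$.
\end{proposition}
\begin{proof}
We consider the objects supported on $\check X_\lambda$. By induction, we assume the claim for the \emph{lower} objects, namely those supported on the boundary.

Let $Q$ be the image in $\check G\times\check G\times\gm$ of the stabilizer of $t^\lambda\in\check G_\cK$ in $(\check G_\cO\times\check G_\cO)\rtimes\gm$. Tensoring $\check\cP_\lambda$ with associated bundles over the open orbit gives an exact functor from $\Rep Q$ to perverse objects modulo lower ones. Up to shifts, its image contains all simple objects.

The group $Q$ is the stabilizer of the leading coefficients of $t^\lambda$ in finitely many representations of $\check G$. So $(\check G\times\check G\times\gm)/Q$ is quasi-affine. Hence every $E\in\Rep Q$ admits an exact sequence
\[
 0\to E'\to E_{m-1}\to\dots\to E_0\to E\to0,
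\]
where the $E_i$ are restricted from $\check G\times\check G\times\gm$. The $E_i$ correspond to words. Take $m$ larger than the cohomological dimension of $Q$, so that the class of this sequence vanishes. Then, modulo lower complexes, $E$ is a direct summand of a finite complex of words. So $\check U$ takes all objects supported on $\check X_\lambda$ into $\cD$.

Put $T^i:=H^i\circ\check U$. For $i\ge2$, the functor $T^i$ inverts maps with lower kernel and cokernel. So these functors give a $\delta$-functor on $\Rep Q$. It vanishes on the $E_j$, so the iterated connecting map $T^i(E)\to T^{i+m}(E')$ is injective. This map depends only on the class of the sequence, and so it is zero. Thus $T^i=0$ for $i\ge2$ on all perverse objects supported on $\check X_\lambda$.

Let $\cF$ be simple with support $\check X_\lambda$. By Proposition~\ref{pr:gen}(iii), it is the quotient of a word by a perverse object $\cF'$ supported on $\check X_\lambda$. So $T^1(\cF)\subset T^2(\cF')=0$. The same argument with right resolutions gives $T^i=0$ for $i<0$.
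\end{proof}

\subsection{Proof of Theorem~\ref{th:KP}}
\emph{Construction of $\Sigma$.} Let $\cD'$ be the monoidal abelian category of objects $X\in\cD^\heartsuit$ equipped with a meromorphic isomorphism
\[
 X\circ V[[z]]\to V[[z]]\circ X
\]
for each irreducible representation $V$ of $G$. By Lemma~\ref{lm:R} with $\cF'=V$, the functor $U$ lifts to $U'\colon\KP_G\to\cD'$. By the same lemma with $\cF'=\check S(V)$ and by Proposition~\ref{pr:exact}, $\check U$ lifts to $\check U'\colon\KP_{\check G}\to\cD'$. Both lifts are exact and monoidal.

A morphism $U\cF\to U\cF'$ is a family of morphisms $f_\chi\colon\cF\to\cF'$. Let $V$ have central character $\psi$. Since $r$ is functorial, the family commutes with $r$ if and only if $f_{\chi+\psi}=f_\chi$ for all $\chi$. Likewise, a subobject of $U\cF$ is a family of subobjects of $\cF$, and it is preserved by all the maps $r$ if and only if the family is constant. So $U'$ is fully faithful, and its image is closed under subquotients.

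We claim that the isomorphisms \eqref{eq:letters} hold in $\cD'$ when $M\in\Rep G$ and $W$ is perverse. For the first one, both maps $r$ are the symmetry, by Proposition~\ref{pr:S}(ii).

Consider the second one. For $W=W_0^{(m)}$ we compare two maps between torsion free sheaves, and they agree generically by the computation following \eqref{eq:twoR}. The equality passes to tensor products and subquotients, hence to all free bundles generated in dilation degree zero. A general perverse $W$ has a finite increasing filtration with graded pieces $W_k[k]\langle-k\rangle$, where the $W_k$ are such bundles. Both maps respect this filtration and agree on the graded pieces. They are equal, because there are no negative Ext groups between sheaves.

It follows that $\check U'$ takes words into the image of $U'$. By Proposition~\ref{pr:gen}(i), it takes all of $\KP_{\check G}$ there. We obtain an exact monoidal functor $\Sigma$ with $U\Sigma\simeq\check U$, commuting with shifts. It is faithful, because the unit embeds into $\cF\star\cF^\vee$ for every $\cF\ne0$.

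\emph{The functor $\Sigma$ is an equivalence.} Exchange $(G,\epsilon)$ and $(\check G,-\epsilon)$. This exchanges $S$ and $\check S$, and gives a functor $\check\Sigma\colon\KP_G\to\KP_{\check G}$. By \eqref{eq:letters}, the exact faithful functor $\Theta=\check\Sigma\Sigma$ satisfies $\Theta(Y)\simeq Y$ for every word $Y$.

The subquotients of sums of copies of $Y$ form the category of finite-dimensional modules over a finite-dimensional algebra $A$, and $Y$ is a faithful $A$-module. The functor $\Theta$ preserves this category. It does not decrease lengths and it preserves the length of $Y$, so it permutes the simple $A$-modules. Some power $\Theta^k$ fixes them.

The composition of $\Theta^k$ with the forgetful functor is then represented by a projective module isomorphic to $A$. So $\Theta^k$ is the restriction of scalars along an endomorphism $\phi$ of $A$. As $\phi^*Y\simeq Y$ is faithful, $\phi$ is injective, hence bijective. By Proposition~\ref{pr:gen}(i) these subcategories exhaust $\KP_{\check G}$, so $\Theta$ is an equivalence. The same holds for $\Sigma\check\Sigma$. Hence $\Sigma$ is an equivalence.

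\emph{Simple objects.} Generically, $\Phi$ takes the character $e^\nu$ to the point $t^{-\epsilon\nu}$. So under $\check U$, the weight $\lambda$ at the point $t^\mu$ acts on characters by $e^{-\epsilon\mu}D_{\epsilon\lambda}$, up to a power of $q$. The $D_\lambda$ restrict to distinct ring homomorphisms on $\sW$-invariant characters, so they are linearly independent there. Take $\epsilon=1$. Comparing with \eqref{eq:diff}, we see that $c_{\lambda,-\mu}(\Sigma\cF)$ and $c_{\mu,\lambda}(\cF)$ agree up to a power of $q$.

Identify the two sets of labels by $(\mu,\lambda)\mapsto(\lambda,-\mu)$. Then $\Sigma$ induces a permutation $\pi$ of the labels. Order the labels for $G$ first by $\lambda$, and then by $\mu$ as a weight of the centralizer of $\lambda$. This order is well-founded. We have $c_a(\cP_a)\ne0$, and $c_a(\cP_b)\ne0$ implies $a\le b$. Hence $a\le\pi(a)$ for all $a$. If $\pi$ moved some label, take a minimal such label $b$. Then $\pi^{-1}(b)<b$ would be moved as well, a contradiction. So $\pi$ is the identity.\qed

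\subsection{Proof of Theorem~\ref{th:derived}}
By Proposition~\ref{pr:gen}(ii) and the universal property of the bounded derived category, $\Sigma$ extends to a monoidal equivalence $\check\cA^+\simeq\cA^+$. The mapping spaces in $\cD^\heartsuit$ are discrete. So $U\Sigma\simeq\check U$ is an isomorphism of monoidal functors to the $\infty$-category $\cE$, and it extends to $\check\cA^+$ as well. This says that $\Phi$ intertwines the two actions.

All our functors are linear over the shifts. Adjoining $\langle\frac12\rangle$, we obtain $\Rep\bT$-linear equivalences $\check\cA\simeq\cA$ and $\check\cN\simeq\cM$. Now pass to ind-completions, tensor with the category of vector spaces over $\Rep\bT$, and take compact objects. This de-equivariantization recovers the categories of coherent sheaves on the underlying stacks, together with their $\bT$-actions.\qed

\end{document}
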